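\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{defin}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eb}{\hfill q.e.d.\medskip}

\begin{document}

\title{Liouville integrability of additive and multiplicative quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach a Lax matrix to each vertex of an arbitrary quiver. We prove
that the spectral invariants of these matrices form a Liouville
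integrable system on every symplectic leaf of every Nakajima quiver
variety and of every multiplicative quiver variety. All their level
sets, including the singular ones, are Lagrangian.
\end{abstract}

\tableofcontents

\section{Introduction}

Quiver varieties were introduced by Nakajima \cite{Nak}. They resemble
moduli spaces of Higgs bundles in many ways. The latter are algebraic
integrable systems \cite{Hit}, and it has long been expected that quiver
varieties are integrable too, with an analog of the Hitchin map (see
\cite{FR}, \cite{RS}). The problem is to find Poisson commuting regular
functions, of which half the dimension are independent.

This has been done for quivers of special shape. The quiver with one
loop gives Calogero--Moser systems \cite{Wil}, and cyclic quivers give
their generalizations \cite{CS}. Star-shaped quivers lead to Gaudin
models, or to Hitchin systems on the projective line \cite{FR}. Rayan
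and Schaposnik \cite{RS} treated stars with loops at the central vertex,
under assumptions on the dimension vector.

Multiplicative quiver varieties were defined in \cite{CBS}, and their
symplectic structure was found in \cite{VdB}, \cite{Y}. Here integrable
systems are known for framed cyclic quivers \cite{CF}, \cite{F}.
Character varieties of surfaces are close relatives of these spaces. For
$SL_2$ the traces along disjoint simple curves form an integrable system
\cite{Gol}. In higher rank they give only a degenerate integrable system
\cite{AR}. Alekseev \cite{Al} found a larger commutative family by means
of a transfer matrix. Other systems were constructed on the Hitchin
component \cite{SWZ} and, from dimer models, for certain punctured
surfaces \cite{KO}. As far as we know, the problem has remained open for
a general quiver in both the additive and the multiplicative case.

In this paper we solve it in both cases (Theorem \ref{main}). There are
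no restrictions on the quiver, the dimension vector, the deformation and
stability parameters, or the symplectic leaf. The Hamiltonians are
explicit, and every level set is Lagrangian. The proof also applies to
$GL_n$ character varieties of any genus with arbitrary local conjugacy
classes. In the additive case we show that on the stable locus the flows
are linear on generalized Jacobians, and we quantize the Hamiltonians.

We also prove degenerate integrability, following the idea used by
Reshetikhin \cite{R} for Poisson
Lie groups, which extends the work \cite{GS} on Toda flows. He takes
conjugation invariant Hamiltonians and factors them through a Poisson
map $\psi$. This map records two copies of the Lax matrix up to
conjugation by a subgroup, and its fibers are governed by centralizers.
The result is a degenerate integrable system. An arrow $x$ of a quiver
and its dual $y$ also give two copies of one spectrum, namely $xy$ at
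the head and $yx$ at the tail. We show in Section \ref{deg} that the
corresponding map $\psi$ makes every leaf degenerately integrable. The
reason is that, once these spectra are fixed, the symplectic form is a
sum of contributions of single vertices.

It remains to complete the system at one vertex. For this we use the
Gaudin matrix, as Nekrasov \cite{Nek} did for Hitchin systems on nodal
curves, and Alekseev's transfer matrix. Their commutativity is known.
The difficulty is completeness: a quiver can force non-regular conjugacy
classes and singular spectral curves, so the usual count by the genus is
not available. We prove instead that every isospectral family is
isotropic. In the additive case we combine a residue argument in the
manner of \cite{KP} with the use of invariant flags, as in the proof
that the global nilpotent cone is Lagrangian \cite{Gi}, \cite{BKV}. In
the multiplicative case we use the fact that the symplectic form comes
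from $K_2$, an idea which we take from Fock and Goncharov \cite{FG}.

\section{Quiver varieties}

\subsection{Additive quiver varieties}

Fix a finite quiver with vertices $I$ and arrows $E$. Loops and multiple
arrows are allowed, and isolated vertices are discarded. Add a reverse
arrow $\bar a$ for each $a\in E$ and set $\bar{\bar a}=a$, $\e(a)=1$,
$\e(\bar a)=-1$. The letter $h$ denotes an arrow of the doubled quiver,
with source $s(h)$ and target $t(h)$. Put $V_i=\C^{n_i}$ and
\[
\R=\bigoplus_h \Hom(V_{s(h)},V_{t(h)}),\qquad
G=\prod_{i\in I}GL(V_i),\qquad \tilde G=\prod_h GL(V_{t(h)}).
\]
The group $\tilde G$ acts on $\R$ by
$x_h\mapsto g_hx_hg_{\bar h}^{-1}$, and $G$ is embedded in it
diagonally. The symplectic form and the components of the moment map of
$\tilde G$ are
\begin{equation}\label{add}
\omega=\sum_{a\in E}\tr(dx_{\bar a}\wedge dx_a),\qquad
X_h=\e(h)\,x_hx_{\bar h}.
\end{equation}
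For $\lambda\in\C^I$ let $Z\subset\R$ be the variety defined by
$\sum_{t(h)=i}X_h=\lambda_i$, $i\in I$. For a character $\theta$ of $G$
the quiver variety is the quotient $\M=Z^{ss}/\!/G$ of the
$\theta$-semistable locus. Framed quiver varieties are a special case:
one adds a vertex with $n_i=1$ \cite{CB}.

\subsection{Multiplicative quiver varieties}

Now let $\R$ denote the open subset where all $1+x_hx_{\bar h}$ are
invertible, and put
\[
X_h=(1+x_hx_{\bar h})^{\e(h)}.
\]
Order the arrows with a given target. All products are taken in this
order, and $X_{<h}$ is the product of the factors which precede $X_h$.
For invertible matrices write
\begin{equation}\label{cocycle}
(g|g')=\tr(g^{-1}dg\wedge dg'\,g'^{-1}).
\end{equation}
The two-form of \cite{VdB}, \cite{Y} is, up to a constant factor,
\begin{equation}\label{mult}
\omega=\sum_h\e(h)\tr\big((1+x_hx_{\bar h})^{-1}dx_h\wedge dx_{\bar h}\big)
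+\sum_h(X_{<h}|X_h).
\end{equation}
The first sum makes $\R$ a quasi-Hamiltonian $\tilde G$-space with
moment map $(X_h)$. The second comes from fusion \cite{AMM} to the group
$G$. For $q\in(\C^\times)^I$ define $Z$ by $\prod_{t(h)=i}X_h=q_i$. The
multiplicative quiver variety is again $\M=Z^{ss}/\!/G$.

Below we use the same notation in the two cases. A statement refers to
both unless one is specified.

\subsection{Symplectic leaves}

Points of $\M$ are isomorphism classes of polystable representations
$\bigoplus_j (x^{(j)})^{\oplus k_j}$, where the $x^{(j)}$ are stable and
pairwise non-isomorphic. Fixing the multiplicities $k_j$ and the
dimension vectors of the summands gives a finite stratification of $\M$.
A \emph{symplectic leaf} is a connected component $S$ of a stratum. Let
$Z_S\to S$ be the variety of polystable points of $Z$ over $S$. We need
two standard facts.
\begin{itemize}
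\item $S$ is smooth and has a symplectic form $\omega_S$ whose pull-back
to $Z_S$ is the restriction of $\omega$.
\item Restriction of $G$-invariant functions from $\R$ to $S$ preserves
Poisson brackets.
\end{itemize}
On the stable locus these are the theorems on Hamiltonian and
quasi-Hamiltonian reduction \cite{Nak}, \cite{AMM}, \cite{Y}. The other
strata reduce to this case (compare \cite{BS}). Indeed, a stratum is a
free quotient, by a permutation group, of an open subset of a product of
stable loci. On direct sums $\omega$ restricts to
$\sum_jk_j\omega^{(j)}$. Finally, the Hamiltonian vector field of an
invariant function is invariant, so it is tangent to the space of direct
sums, which is the fixed locus of $\prod_jGL_{k_j}$.

\subsection{Poisson brackets}

Let $f,f'$ be $G$-invariant functions of the matrices $X_h$. Define
their gradients by $df=\sum\tr(D_h\,dX_h)$ and
$df'=\sum\tr(D'_h\,dX_h)$. Up to a nonzero constant, $\{f,f'\}$ is a sum
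over the vertices. Number the arrows with a given target by $1,\dots,m$.
In the additive case the contribution of this vertex is the Lie--Poisson
bracket
\begin{equation}\label{br-add}
\sum_j\tr\big(X_j[D_j,D'_j]\big).
\end{equation}
In the multiplicative case it is
\begin{equation}\label{br-mult}
\sum_j\tr\big(X_j^2[D_j,D'_j]\big)
-\sum_{l<j}\tr\big([X_l,D_l][X_j,D'_j]-[X_l,D'_l][X_j,D_j]\big).
\end{equation}
This is the quasi-Poisson bracket on the fusion of $m$ copies of $GL_n$.
It applies because a moment map is a quasi-Poisson map and remains so
after fusion \cite[Sections 3, 5, 10]{AKM}.

\section{Two-forms attached to matrices with constant spectrum}

\subsection{The form $\kappa$}

Let $k\subset K$ be fields of characteristic zero, and let
$(\Omega^\bullet_K,d)$ be the complex of differential forms of $K$ over
$k$. We say that a matrix $X$ over $K$ has \emph{constant spectrum} if
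all its eigenvalues lie in $k$. Then $X=gbg^{-1}$ with $g\in GL_n(K)$
and $b$ upper triangular. In the additive case put
\begin{equation}\label{k-add}
\kappa(X)=d\tr(X\,dg\,g^{-1})\in\Omega^2_K.
\end{equation}

The expression (\ref{cocycle}) satisfies
$(g|g')+(gg'|g'')=(g|g'g'')+(g'|g'')$. Hence the rule
\[
(g,\alpha)(g',\alpha')=\big(gg',\ \alpha+\alpha'+(g|g')\big)
\]
defines a central extension of $GL_n(K)$ by $\Omega^2_K$. Write
$\hat g=(g,0)$. In the multiplicative case $X$ is invertible, and we
define a lift $\tilde X$ and a form $\kappa(X)$ by
\begin{equation}\label{k-mult}
\tilde X=\hat g\,\hat b\,\hat g^{-1}=(X,\kappa(X)).
\end{equation}

\begin{lemma}\label{kappa}
The form $\kappa(X)$ does not depend on the choice of $g$. If
$X=gCg^{-1}$ where $C$ has entries in $k$, and $\xi=dg\,g^{-1}$, then
$\kappa(X)=d\tr(X\xi)$ in the additive case and
$\kappa(X)=\tr(X\xi X^{-1}\wedge\xi)$ in the multiplicative case.
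\end{lemma}

\pf Replace $g$ by $gu$ with $u$ upper triangular. The one-form in
(\ref{k-add}) changes by $\sum b_{ll}\,d\log u_{ll}$, which is closed.
For upper triangular matrices we have
\begin{equation}\label{tri}
(u|u')=\sum_l d\log u_{ll}\wedge d\log u'_{ll}.
\end{equation}
Since the diagonal of $b$ is constant, this gives
$\hat u^{-1}\hat b\hat u=(u^{-1}bu,0)$, so (\ref{k-mult}) does not change
either.

Both formulas make sense for any $g$ if we put $b=g^{-1}Xg$. Neither
changes when $g$ is replaced by $gw$ with $w\in GL_n(k)$. By the Bruhat
decomposition two triangularizing matrices are related by $g'=guwu'$,
with $u,u'$ upper triangular and $w$ a permutation matrix. This proves
the first statement. The second follows, because $C$ can be
triangularized over $k$ and $(gC|g^{-1})=\tr(X\xi X^{-1}\wedge\xi)$.
\eb

Thus on a single conjugacy class $\kappa$ is the Kirillov--Kostant form
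or its group analog. The definition by flags has the advantage that it
survives a jump of the Jordan type. For $c\in k^\times$ we have
$\kappa(cX)=c\kappa(X)$ in the additive case and $\kappa(cX)=\kappa(X)$
in the multiplicative case. In both cases $\kappa$ vanishes on constant
scalar matrices.

\begin{defin}
Let $X_1,\dots,X_m$ have constant spectrum. In the additive case assume
that $\sum X_j=\lambda\in k$ and put
$\sigma(X_1,\dots,X_m)=\sum_j\kappa(X_j)$. In the multiplicative case
assume that $X_1\cdots X_m=q\in k^\times$ and define $\sigma$ by
$\tilde X_1\cdots\tilde X_m=(q,\sigma)$, that is,
\[
\sigma(X_1,\dots,X_m)=\sum_j\kappa(X_j)+\sum_j(X_1\cdots X_{j-1}|X_j).
\]
\end{defin}

\begin{lemma}\label{ss}
The form $\sigma$ is invariant under simultaneous conjugation by
$GL_n(K)$. If all $X_j$ are block upper triangular, it depends only on
their diagonal blocks.
\end{lemma}

\pf In the additive case conjugation by $g$ adds
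$d\tr(\lambda g^{-1}dg)=0$. In the multiplicative case each $\tilde X_j$
is conjugated by $\hat g$, and $(q,\sigma)$ is central. For the second
statement, triangularize each $X_j$ by a block diagonal matrix. Then all
traces in the definition of $\sigma$ are traces of products of block
triangular matrices.
\eb

\subsection{Dependence on a spectral parameter}\label{curve}

Let $F$ be an algebraically closed field of finite transcendence degree
over $\C$, and let $\Omega^\bullet_F$ denote its forms over $\C$. Let
$\Sigma$ be a smooth connected projective complex curve. We apply the
constructions above to
\[
k=\C(\Sigma),\qquad K=F(\Sigma),\qquad
\Omega^\bullet_K=K\otimes_F\Omega^\bullet_F.
\]
An element of $\Omega^2_K$ is a rational function on the curve
$\Sigma_F$ with values in the finite-dimensional space $\Omega^2_F$.

For $p\in\Sigma(F)$ let $\Oo_p\subset K$ be the local ring. The
differential $d$ maps it to $\Oo_p\otimes_F\Omega^1_F$. We call $p$
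\emph{fixed} if $p\in\Sigma(\C)$, and \emph{moving} otherwise. A fixed
point has a local parameter in $k$, so evaluation at it commutes with
$d$. At a moving point all nonzero elements of $k$ are units.

\begin{lemma}\label{spec}
Let $X$ have constant spectrum and belong to $\gl_n(\Oo_p)$ in the
additive case, or to $GL_n(\Oo_p)$ in the multiplicative case. Then
$\kappa(X)$ is regular at $p$. If $p$ is fixed, its value at $p$ is
$\kappa(X(p))$.
\end{lemma}

\pf The flag variety is projective, so an $X$-invariant complete flag
over $K$ extends to $\Oo_p$. We can therefore take $g\in GL_n(\Oo_p)$ in
(\ref{k-add}) and (\ref{k-mult}), and then all terms are regular. If $p$
is fixed, the eigenvalues of $X(p)$ are complex numbers, $g(p)$
triangularizes $X(p)$, and evaluation commutes with $d$.
\eb

\section{Degenerate integrability of characteristic systems on quiver
varieties}\label{deg}

\subsection{The map $\psi$}

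Let $\mathcal P$ be the categorical quotient by $G$ of the space of all
tuples $(X_h)$, invertible in the multiplicative case. It is a product
over the vertices. Consider the maps
\[
\M\stackrel{\psi}{\longrightarrow}\mathcal P
\stackrel{\pi}{\longrightarrow}\prod_h\C^{\,n_{t(h)}},
\]
where $\psi$ sends $x$ to the class of $(X_h)$, and $\pi$ records the
characteristic polynomials of all $X_h$. Following \cite{R}, we call the
components of $\pi\circ\psi$ \emph{characteristic Hamiltonians}. Their
gradients $D_h$ commute with $X_h$. By (\ref{br-add}) and
(\ref{br-mult}) they Poisson commute with all functions pulled back from
$\mathcal P$.

Let $Y$ be an irreducible subvariety of a leaf $S$. Choose an
irreducible subvariety $Y'\subset Z_S$ which dominates $Y$, and let $F$
be the algebraic closure of $\C(Y')$. We regard $x_h$ and $X_h$ as
matrices over $F$. Rational forms on $Y$ embed into $\Omega^\bullet_F$.

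\begin{proposition}\label{split}
If the characteristic Hamiltonians are constant on $Y$, then
\[
\omega_S|_Y=\sum_{i\in I}\sigma\big(X_h:\ t(h)=i\big).
\]
\end{proposition}

\pf Consider pairs of maps $x:U\to V$, $y:V\to U$ with a given
characteristic polynomial of $xy$. They form finitely many orbits of
$GL(U)\times GL(V)$. Indeed, by the Fitting decomposition such a pair is
the direct sum of an invertible pair and a nilpotent pair. The first is
classified by the Jordan form of $xy$. The second is a direct sum of
strings $v,xv,yxv,\dots$ or $v,yv,xyv,\dots$.

Hence a dense open subset of $Y'$ lies in one orbit of $\tilde G$. Over
$F$ we can write $x_h=g_hx^0_hg_{\bar h}^{-1}$ with complex matrices
$x^0_h$, and then $X_h=g_hX^0_hg_h^{-1}$. Fix $a\in E$ and put $x=x_a$,
$y=x_{\bar a}$, $\xi=dg_a\,g_a^{-1}$,
$\eta=dg_{\bar a}\,g_{\bar a}^{-1}$. Then
\[
dx=\xi x-x\eta,\qquad dy=\eta y-y\xi.
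\]
In the additive case we get
$\tr(y\,dx)=\tr(X_a\xi)+\tr(X_{\bar a}\eta)$. In the multiplicative case
put $M=1+xy$ and $N=1+yx$. Using $M^{-1}x=xN^{-1}$ and $yM^{-1}=N^{-1}y$
we get
\begin{multline*}
\tr(M^{-1}dx\wedge dy)-\tr(N^{-1}dy\wedge dx)\\
=\tr(M\xi M^{-1}\wedge\xi)+\tr(N^{-1}\eta N\wedge\eta).
\end{multline*}
By Lemma \ref{kappa} the pair $a,\bar a$ contributes
$\kappa(X_a)+\kappa(X_{\bar a})$ to (\ref{add}), and also to the first
sum in (\ref{mult}). The second sum in (\ref{mult}) supplies the
remaining terms of $\sigma$.
\eb

\subsection{Dimensions of the two projections}

A system on a symplectic variety of dimension $2d$ is degenerately
integrable \cite{N}, \cite{R} if it has a Poisson algebra of integrals
of transcendence degree $2d-r$ whose center contains $r$ independent
Hamiltonians.

\begin{theorem}
For every symplectic leaf $S$,
\[
\dim\psi(S)+\dim\pi\psi(S)=\dim S.
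\]
Thus the characteristic Hamiltonians form a degenerate integrable system
on $S$.
\end{theorem}

\pf Let $\dim S=2d$ and $\dim\pi\psi(S)=r$. The functions pulled back by
$\psi$ commute with $r$ independent functions, so $\dim\psi(S)\le 2d-r$.

Let $Y$ be a component of a generic fiber of $\pi\psi|_S$. It has
codimension $r$, so $\omega_S|_Y$ has rank at least $2d-2r$. Let
$F'\subset F$ be the algebraic closure of the function field of
$\overline{\psi(Y)}$. A semisimple tuple of matrices is determined up to
conjugation by its invariants. Hence at each vertex the
semisimplification of the tuple $(X_h)$ is conjugate to a tuple over
$F'$. By Lemma \ref{ss} and Proposition \ref{split} the form
$\omega_S|_Y$ comes from $\Omega^2_{F'}$. Its rank is therefore at most
$\dim\psi(Y)\le\dim\psi(S)-r$. This gives $\dim\psi(S)\ge2d-r$.
\eb

\section{Liouville integrability}

\subsection{Lax matrices}

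In the additive case choose complex numbers $z_h$ which are distinct for
distinct arrows with the same target. The Lax matrix of the vertex $i$
is
\[
L_i(z)=\sum_{t(h)=i}\frac{X_h}{z-z_h}\qquad\mbox{or}\qquad
L_i(z)=\prod_{t(h)=i}(z+X_h)
\]
in the additive and the multiplicative case, respectively.

\begin{defin}
The spectral Hamiltonians are the coefficients of the polynomials
$\det(y-L_i(z))$, $i\in I$, in the variables $y,z$. In the additive case
we first multiply by $\prod_{t(h)=i}(z-z_h)^{n_i}$. We denote by
$H:\M\to\C^N$ the map which they define.
\end{defin}

These are regular functions on $\M$. They generate the same algebra as
the values of $\tr L_i(z)^l$.

\begin{lemma}\label{comm}
The spectral Hamiltonians Poisson commute.
\end{lemma}

\pf Functions attached to different vertices commute, because the
bracket is a sum over vertices. At one vertex take $f=\tr L(z)^l$ and
$f'=\tr L(w)^{l'}$ with $z\ne w$.

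In the additive case put $P=lL(z)^{l-1}$ and $P'=l'L(w)^{l'-1}$. Then
$D_j=P/(z-z_j)$, $D'_j=P'/(w-z_j)$, and (\ref{br-add}) equals
\[
\frac{\tr\big((L(z)-L(w))[P,P']\big)}{w-z}=0.
\]

In the multiplicative case put
\[
P_j=l\big((z+X_{j+1})\cdots(z+X_m)(z+X_1)\cdots(z+X_j)\big)^l.
\]
Then $P_0=P_m$, $(z+X_j)D_j=P_{j-1}$ and $D_j(z+X_j)=P_j$. In particular
$[X_j,D_j]=P_{j-1}-P_j$. Define $P'_j$ in the same way and put
$c_j=\tr(X_j[D_j,D'_j])$. Expanding the products gives
\begin{align*}
\tr(P_{j-1}P'_j-P_jP'_{j-1})&=\tr(X_j^2[D_j,D'_j])+(z+w)c_j,\\
\tr(P_{j-1}P'_{j-1}-P_jP'_j)&=(w-z)c_j.
\end{align*}
The double sum in (\ref{br-mult}) telescopes to
$\sum_j\tr(P_{j-1}P'_j-P_jP'_{j-1})$. By the first identity
(\ref{br-mult}) equals $-(z+w)\sum_jc_j$. By the second, $\sum_jc_j=0$.
\eb

\subsection{Isospectral families}

\begin{proposition}\label{iso}
Let $F$ be as in Section \ref{curve}. Let $X_1,\dots,X_m$ be matrices
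over $F$ with $\sum X_j=\lambda\in\C$ in the additive case, or with
$X_1\cdots X_m=q\in\C^\times$ in the multiplicative case. Suppose that
the characteristic polynomial of their Lax matrix $L(z)$ has
coefficients in $\C(z)$. Then the eigenvalues of all $X_j$ lie in $\C$,
and
\[
\sigma(X_1,\dots,X_m)=0.
\]
\end{proposition}

\pf In the additive case $X_j$ is the value of $(z-z_j)L(z)$ at $z_j$.
In the multiplicative case $\det(z+X_j)$ divides $\det L(z)$. This proves
the statement on eigenvalues.

Choose a branched cover $z:\Sigma\to\mathbb P^1$ such that the
eigenvalues of $L$ lie in $k=\C(\Sigma)$. Then $L$ is a matrix with
constant spectrum over $K=F(\Sigma)$.

1. \emph{The additive case.} Consider the rational differential
$\kappa(L)\,dz$ on $\Sigma_F$, with values in $\Omega^2_F$. Here $dz$ is
the differential along the curve. By Lemma \ref{spec} it has no poles
except over $z_1,\dots,z_m$ and $\infty$. Let $p$ lie over $z_j$, with
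ramification index $e_p$. We have
\[
\kappa(L)\,dz=\kappa\big((z-z_j)L\big)\,\frac{dz}{z-z_j}.
\]
By the same lemma the residue at $p$ is $e_p\kappa(X_j)$. Over $\infty$
the matrix $zL$ is regular and has the value $\lambda$, so the residue
is $-e_p\kappa(\lambda)=0$. The residue theorem gives
$\deg(z)\sum_j\kappa(X_j)=0$.

2. \emph{The multiplicative case.} The matrices $A_j=z+X_j$ also have
constant spectrum over $K$. Define $\Theta\in\Omega^2_K$ by
\[
\tilde A_1\cdots\tilde A_m\,\tilde L^{-1}=(1,\Theta).
\]
We claim that $\Theta$ has no poles. At a moving point $p$ all $A_j$ and
$L$ lie in $GL_n(\Oo_p)$, since their determinants belong to $k^\times$.
So $\Theta$ is regular there by Lemma \ref{spec}.

Let $p$ be a fixed point, with a local parameter $u\in k$. By Lemma
\ref{log} of the Appendix, $\Theta$ is an integer combination of forms
$d\log a\wedge d\log a'$ with $a,a'\in K^\times$. Write $a=u^ea_0$ with
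$a_0\in\Oo_p^\times$. Since $du=0$, the form $d\log a=d\log a_0$ is
regular at $p$. This proves the claim.

As $\Sigma_F$ is projective and connected, $\Theta$ is constant. We
evaluate it at two points by Lemma \ref{spec}. Over $z=0$ we have
$A_j=X_j$ and $L=q$, so the value is $\sigma(X_1,\dots,X_m)$. The form
$\Theta$ does not change if $A_j$ and $L$ are replaced by $z^{-1}A_j$
and $z^{-m}L$. Over $z=\infty$ these matrices are regular and equal to
$1$, so the value is $0$.
\eb

\subsection{Integrability on symplectic leaves}

We call a subvariety of a $2d$-dimensional symplectic variety Lagrangian
if each of its components has dimension $d$ and the symplectic form
vanishes on the smooth locus of each component.

\begin{theorem}\label{main}
Let $\M$ be any additive or multiplicative quiver variety, and let $S$
be a symplectic leaf of $\M$ of dimension $2d$. The spectral
Hamiltonians Poisson commute on $S$ and generate an algebra of
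transcendence degree $d$. Every nonempty fiber of $H|_S$ is Lagrangian.
\end{theorem}

\pf Let $Y$ be a component of a fiber of $H|_S$. Choose the field $F$ as
in Section \ref{deg}. At every vertex the matrices $X_h$ satisfy the
assumptions of Proposition \ref{iso}. Hence the characteristic
Hamiltonians are constant on $Y$ and all the forms $\sigma$ vanish. By
Proposition \ref{split}, $\omega_S|_Y=0$. Therefore $\dim Y\le d$, and
so $\dim H(S)\ge d$.

By Lemma \ref{comm} the rank of $dH$ on $S$ is at most $d$. Thus
$\dim H(S)=d$. By the theorem on the dimension of fibers, every
component of every fiber has dimension at least $d$.
\eb

\begin{corollary}
There are $d$ polynomials in the spectral Hamiltonians which define a
flat map $S\to\C^d$ with Lagrangian fibers. Suppose that $\M$ is
additive, $\lambda=0$ and $\M=S$, as for Nakajima varieties with generic
stability. Then this map can be chosen surjective and equivariant for
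dilations.
\end{corollary}

\pf Compose $H$ with a Noether normalization of $\overline{H(S)}$. We
get an equidimensional map of smooth varieties, which is therefore flat.
In the second case the Hamiltonians are homogeneous, and the
normalization can be chosen homogeneous. The image is open and invariant
under dilations. It contains $0$, because $\M$ is projective over the
cone $Z/\!/G$, so that limits under contraction exist in $\M$. Hence the
image is $\C^d$.
\eb

\subsection{Character varieties}

Fix conjugacy classes $\mathcal C_1,\dots,\mathcal C_l$ in $GL_n(\C)$,
$l\ge0$. Let $\mathcal X$ be the variety of irreducible solutions of
\[
\prod_{j=1}^gA_jB_jA_j^{-1}B_j^{-1}\cdot C_1\cdots C_l=1,\qquad
C_j\in\mathcal C_j,
\]
modulo conjugation, with the Atiyah--Bott--Goldman symplectic form. Put
\[
L(z)=\prod_{j=1}^g(z+A_jB_jA_j^{-1})(z+B_j^{-1})\cdot(z+C_1)\cdots(z+C_l).
\]

\begin{theorem}
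The coefficients of $\det(y-L(z))$ form a Liouville integrable system on
each component of $\mathcal X$. All their nonempty level sets are
Lagrangian.
\end{theorem}

\pf By \cite{AMM}, $\mathcal X$ is obtained by fusion and reduction from
the classes $\mathcal C_j$ and $g$ copies of the double. The double
consists of pairs $(A,B)$, with the action
$(A,B)\mapsto(g_1Ag_2^{-1},g_2Bg_2^{-1})$ and the moment map
$(ABA^{-1},B^{-1})$. So (\ref{br-mult}) holds for the $2g+l$ matrices
which enter $L(z)$, and Lemma \ref{comm} applies.

Orbits in the double correspond to conjugacy classes of $B$. Hence
finitely many of them have a given spectrum. On an orbit in a
quasi-Hamiltonian space the moment map condition determines the
two-form: it is the pull-back of the form $\kappa$ on the conjugacy
class. These two facts give Proposition \ref{split} for $\mathcal X$,
with one vertex. The proof of Theorem \ref{main} now applies.
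\eb

\subsection{Angle variables}

Let $\M$ be additive and let $S$ be a leaf in its stable locus. We
linearize the flows by the usual twisting with line bundles on spectral
curves (see \cite{Hit}, \cite{Be}).

Fix a value $c$ of $H$. Let $\Delta_i$ be the divisor on $\mathbb P^1$
formed by the points $z_h$ with $t(h)=i$. Then $L_i(z)\,dz$ is a Higgs
field on $V_i\otimes\Oo$ with values in
$\mathcal K_i=\Omega^1_{\mathbb P^1}(\Delta_i+\infty)$. Its spectral
curve $\rho_i:\Gamma_i\to\mathbb P^1$ depends only on $c$. It may be
singular or non-reduced. The sheaf of algebras
\[
\mathcal A_i=\rho_{i*}\Oo_{\Gamma_i}=\bigoplus_{0\le l<n_i}\mathcal K_i^{-l}
\]
acts on $V_i\otimes\Oo$. Let $J_i$ be the identity component of the
group of line bundles on $\Gamma_i$ trivialized over
$\rho_i^{-1}(\Delta_i)$. Since $H^0(\mathcal A_i(-\Delta_i))=0$, this is
a commutative algebraic group with Lie algebra
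$H^1(\mathcal A_i(-\Delta_i))$ \cite[Chapter 8]{BLR}. Put
$J=\prod_iJ_i$.

\begin{theorem}
For generic $c\in H(S)$ each component $Y$ of $S\cap H^{-1}(c)$ is
birational to a quotient of $J$ by a closed subgroup. The vector fields
of the spectral Hamiltonians become translation invariant.
\end{theorem}

\pf Let $x$ represent a point of $Y$ and let $(\ell_i)\in J$. The Higgs
bundle $(V_i\otimes\Oo)\otimes_{\mathcal A_i}\rho_{i*}\ell_i$ is locally
isomorphic to the original one. Its fibers at the points $z_h$ are
identified with $V_i$, compatibly with the residues. For $\ell_i$ in a
Zariski neighborhood of the identity the underlying vector bundle is
trivial. After a choice of trivialization the identifications of the
fibers become matrices $g_h\in GL(V_i)$. The new residues are
$g_hX_hg_h^{-1}$, and the scalar residue at $\infty$ is unchanged.

Therefore $x'_h=g_hx_hg_{\bar h}^{-1}$ is a point of $Z$ with the same
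value of $H$. It is well defined modulo $G$, and it is stable for
$(\ell_i)$ near the identity. Since tensor product is associative, we
obtain a rational action of $J$ on $Y$.

Take $w\in\C$ outside $\Delta_i$. The principal part of
$L_i(z)^{l-1}/(z-w)$ at $w$ defines a class in
$H^1(\mathcal A_i(-\Delta_i))$ which does not depend on $x$. As an
endomorphism of $V_i\otimes\Oo$, this expression is the sum of
$L_i(w)^{l-1}/(z-w)$ and a term regular at $w$. Away from $w$ the first
summand gives the first order trivialization of the twisted bundle.
Hence the class acts, up to sign, by
\[
\delta g_h=\frac{L_i(w)^{l-1}}{w-z_h},\qquad t(h)=i.
\]
These are the gradients $D_h$ of $\tr L_i(w)^l/l$. Since $(X_h)$ is the
moment map of $\tilde G$, the class generates the Hamiltonian vector
field of this function, up to sign.

For generic $c$ these vector fields span the tangent spaces of $Y$, by
Theorem \ref{main}. By Weil's theorem \cite{We} a rational action is
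birationally equivalent to a regular one. This regular action of $J$ has
an open orbit, which proves the theorem.
\eb

\subsection{Quantization}

We stay in the additive case. Let $\mathcal D$ be the algebra of
polynomial differential operators in the variables $x_a$, $a\in E$. Let
$\mathfrak g$ be the Lie algebra of $G/\C^\times$. For a character
$\chi$ of $\mathfrak g$ the quantized quiver variety is
\[
\mathcal D_\chi=
\big(\mathcal D/\mathcal D\,\{\xi-\chi(\xi):\xi\in\mathfrak g\}\big)^G.
\]
Assume that the moment map $\mu:\R\to\mathfrak g^*$ is flat. Then its
components form a regular sequence, and the associated graded algebra of
$\mathcal D_\chi$ is $\C[\mu^{-1}(0)]^G$. Let $2d$ be its Krull
dimension.

\begin{corollary}
The algebra $\mathcal D_\chi$ contains $d$ commuting algebraically
independent elements whose symbols are spectral Hamiltonians.
\end{corollary}

\pf By \cite{FFR}, \cite{T}, the spectral invariants of the Gaudin
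matrix are symbols of commuting $GL_n$-invariant elements of
$U(\gl_n)^{\otimes m}$. Take these elements at each vertex and map them
to $\mathcal D$ by the action of $\tilde G$. They descend to commuting
elements of $\mathcal D_\chi$ which lift the spectral Hamiltonians. By
Theorem \ref{main}, applied to a leaf of dimension $2d$, there are $d$
of them with algebraically independent symbols.
\eb

\section{Conclusion}

Every symplectic leaf of an additive or multiplicative quiver variety
carries two integrable structures. The spectra attached to the arrows
give a degenerate integrable system. The spectral curves attached to the
vertices refine it to a Liouville integrable system whose fibers are all
Lagrangian.

Some questions are not answered here. We linearized and quantized the
flows only in the additive case. We did not describe the relations among
the spectral Hamiltonians, so we do not know when the image of $H$
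itself is an affine space. Unlike the Hitchin map, $H$ is not proper in
general, and it would be interesting to compactify its fibers.

\section{Appendix. Logarithmic forms}

Let $k\subset K$ be fields of characteristic zero. Denote by
$\Omega^2_{\log}\subset\Omega^2_K$ the additive subgroup generated by
the forms $d\log a\wedge d\log a'$, $a,a'\in K^\times$.

We use two facts about $SL(K)=\bigcup_nSL_n(K)$
\cite[\S\S 5, 8, 9]{Mil}. The Steinberg group $St(K)$ is its universal
central extension. The kernel $K_2(K)$ is generated by symbols, and a
symbol is a commutator of lifts of two diagonal matrices.

\begin{lemma}\label{log}
Suppose that $A_1,\dots,A_m\in GL_n(K)$ and $L=A_1\cdots A_m$ have
constant spectrum. Then
$\tilde A_1\cdots\tilde A_m\tilde L^{-1}=(1,\Theta)$ with
$\Theta\in\Omega^2_{\log}$.
\end{lemma}

\pf Replace each of these matrices $A$ by $\diag(A,\det A^{-1})$. The
new entries lie in $k$, so $\Theta$ does not change. Thus we may work in
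$SL(K)$. The triangularizing matrices can also be taken in $SL(K)$.

Let $\mathcal E$ be the central extension of $SL(K)$ by
$\Omega^2_K/\Omega^2_{\log}$ defined by (\ref{cocycle}). Let
$B\subset SL(K)$ be the upper triangular subgroup. By (\ref{tri}) the
map $b\mapsto\hat b$ is a homomorphism $B\to\mathcal E$. In particular,
lifts of diagonal matrices commute in $\mathcal E$. The canonical map
$St(K)\to\mathcal E$ therefore kills $K_2(K)$. It gives a homomorphism
$\tau:SL(K)\to\mathcal E$ which splits the extension.

The map $\nu(b)=\tau(b)\hat b^{-1}$ is a homomorphism from $B$ to the
center of $\mathcal E$. It is trivial on the unipotent subgroup $[B,B]$.
Let $t\in B$ be diagonal and let $w\in SL(K)$ be a signed permutation
matrix. Since $dw=0$, we have $\hat w\hat t\hat w^{-1}=(wtw^{-1},0)$, and
so $\nu(wtw^{-1})=\nu(t)$. The elements $t\,wt^{-1}w^{-1}$ generate the
diagonal subgroup: for $t=\diag(a,1,a^{-1})$ and $w$ exchanging the
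first two coordinates we get $\diag(a,a^{-1},1)$, and similarly in the
other positions. Hence $\nu$ is trivial.

It follows that $\tau(gbg^{-1})=\hat g\hat b\hat g^{-1}$. In other
words, $\tau(A)=\tilde A$ in $\mathcal E$ for every $A$ with constant
spectrum. Since $\tau$ is a homomorphism,
$\tilde A_1\cdots\tilde A_m=\tilde L$ in $\mathcal E$.
\eb

\end{document}
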